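\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Quasimaps and orderability of toric contact manifolds}
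\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide the orderability question of Eliashberg--Polterovich for all
toric contact manifolds of Reeb type. If the moment cone is cut out by
primitive inequalities $l_i\ge 0$, then a positive contractible loop of
contactomorphisms exists exactly when the inequalities $l_i\ge 1$ cut
out a Delzant polyhedron. Following Woodward's treatment of toric moment
fibers, we obstruct such loops on the vector space of which the
symplectization is a quotient. The obstruction is a critical point of
the Hori--Vafa potential, which may exist only $p$-adically. In the
remaining cases we obtain the loops by bending McDuff's probes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Y$ be a closed cooriented contact manifold. A contact isotopy is
{\em positive} resp. {\em non-negative} if its contact Hamiltonian is.
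For elements of the universal cover of the identity component of the
contactomorphism group, write $\phi\preceq\psi$ if $\phi^{-1}\psi$ is
represented by a non-negative isotopy. This relation is transitive and
bi-invariant, and $Y$ is {\em orderable} if it is also antisymmetric.
Eliashberg--Polterovich \cite[Criterion 1.2.C]{EP} showed that $Y$ is
orderable if and only if it has no positive contractible loop of
contactomorphisms. Deciding which contact manifolds are orderable, and
which prequantization spaces in particular, has been a basic problem
since then. The answer is delicate. Odd-dimensional real projective
spaces are orderable by Givental's non-linear Maslov index \cite{Gi90},
while the spheres $S^{2n-1}$, $n\ge2$, are not, by
Eliashberg--Kim--Polterovich \cite{EKP}.

Toric contact manifolds have served as the main testing ground. Lens
spaces are orderable by Milin \cite{Mi} and Sandon \cite{Sa}, see also
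\cite{GKPS}. Borman--Zapolsky \cite{BZ} proved orderability for certain
prequantizations of even monotone toric manifolds, and Tervil \cite{Te}
found translated points over monotone toric bases. Floer-theoretic
criteria for prequantizations were given by Bae--Kang--Kim \cite{BKK},
under monotonicity assumptions, and by Cant--Kilgore--Zhang \cite{CKZ},
for non-primitive Euler classes. In the opposite direction,
Hedicke--Shelukhin \cite{HS} derived non-orderability from open books,
for example those coming from subcritical polarizations; see also
Hedicke \cite{He}. Marinkovi\'c--Pabiniak \cite{MP} suggested that
non-orderability should be tied to displaceability of all
pre-Lagrangian toric fibers. To our knowledge no general criterion was
available, even for the circle bundles over $S^2\times S^2$.

Our starting point is Woodward's approach \cite{Wo} to toric moment
fibers. He writes a toric variety as a quotient of a vector space by a
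torus $G$, lifts the Hamiltonian, and works $G$-equivariantly upstairs,
where there are no holomorphic spheres. A critical point of the
Hori--Vafa potential then obstructs displacement. Two features of this
approach matter here. It is insensitive to singularities of the
quotient, so it applies to the cone over a toric contact manifold and
needs no filling. It also requires no virtual counts, so one may work
over the integers.

The result is the following. Let $T$ be a torus of dimension $n\ge2$
with Lie algebra $\ft$ and lattice $\ft_\Z$. Let $Y$ be a closed
connected toric contact manifold of dimension $2n-1$ which is of
{\em Reeb type}, that is, some element of $\ft$ generates a Reeb vector
field. Its moment cone has the form
$$ C=\{x\in\ft^\vee \mid l_i(x)\ge0,\ i=1,\dots,d\},\qquad
   l_i(x)=\lan x,v_i\ran, $$
where $v_1,\dots,v_d\in\ft_\Z$ are the primitive inward normals to the
facets. Moving each facet inward by one unit gives the polyhedron
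$$ P=\{x\in\ft^\vee \mid l_i(x)\ge1,\ i=1,\dots,d\}. $$
We call $P$ {\em Delzant} if at each vertex the normals of the facets
meeting there form a basis of $\ft_\Z$.

\begin{theorem}\label{main}
$Y$ is orderable if and only if $P$ is not Delzant.
\end{theorem}

\noindent In algebraic terms $P$ is the polyhedron of the canonical
divisor, so $Y$ fails to be orderable exactly when the small
modification of its cone with relatively ample canonical class is
smooth. We do not treat toric contact manifolds that are not of Reeb
type.

\begin{example}
For the sphere $P$ is a translated orthant, and we recover the theorem
of \cite{EKP}. In general $\pi_1(Y)$ is the quotient of $\ft_\Z$ by the
span of the $v_i$ \cite{Le04}. So $Y$ is orderable whenever it is not
simply connected.
\end{example}

\begin{example}
Let $Y$ be the prequantization of $\prod_j\C\PP^{m_j}$, where a line in
the $j$-th factor has area $a_j\in\Z_{>0}$.

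\begin{proposition}
$Y$ is non-orderable if and only if the maximum of the numbers
$(m_j+1)/a_j$ is attained for a single $j$, and $a_j=1$ for this $j$.
\end{proposition}

\begin{proof}
The cone consists of the non-negative solutions $(y,t)$ of
$\sum_{i=0}^{m_j}y_{j,i}=a_jt$, the lattice consists of the integer
solutions, and the $y_{j,i}$ define the facets. The vertices of $P$ lie
at $t=\max_j (m_j+1)/a_j$. At a vertex all the $y_{j,i}$ equal one for
the factors attaining the maximum, and $m_j$ of them do for each other
factor. These are $n$ in number iff the maximum is attained once. They
are then lattice coordinates iff $a_j=1$ for that factor.
\end{proof}

\noindent Thus the circle bundle over $S^2\times S^2$ with areas
$a\le b$ is orderable unless $a=1<b$. For areas $(2,3)$ the Euler class
is primitive and the base is not monotone, and the proof of orderability
is $2$-adic; see Example \ref{twothree}.
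\end{example}

\begin{example}
Let $Y$ be the prequantization of a toric manifold whose moment polytope
$\Pi$ has integral vertices.

\begin{proposition}
If $\Pi$ has lattice width at least two then $Y$ is orderable. If
$\dim\Pi=2$, then $Y$ is non-orderable if and only if $\Pi$ has width
one and is not a unit square.
\end{proposition}

\begin{proof}
Here $C$ is the cone over $\Pi\times\{1\}$. Suppose that $P$ is Delzant.
The normal cones of its vertices cover the cone spanned by the $v_i$, so
the last coordinate is a non-negative integer combination of the $l_i$.
Hence $0\le l_i\le1$ on $\Pi$ for some $i$. A Delzant polygon of width
one is a unit triangle, which gives $S^5$, or a trapezoid whose parallel
sides have lengths $k_1,k_2\ge1$. For the trapezoid
$l_1+l_2=k_1l_3+k_2l_4$. If $k_1+k_2>2$ the vertices of $P$ correspond
to the bases $\{v_1,v_3,v_4\}$ and $\{v_2,v_3,v_4\}$. If $k_1=k_2=1$
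then four facets meet at a vertex.
\end{proof}
\end{example}

The proof of orderability occupies Sections
\ref{quotient}--\ref{rigid}. We keep Woodward's setting and his critical
point criterion. In place of Floer trajectories we use a
finite-dimensional space of polynomial loops, as in Conley--Zehnder
\cite{CZ}, with Lagrange multipliers for $G$, as in Givental
\cite{Gi95}. We also use redundant inequalities, following
Wilson--Woodward \cite{WW}. The new point is that the critical point may
lie in a field whose valuation is non-trivial on $\Z$. Such a point
exists whenever $P$ is not Delzant, and it detects an Euler class in
integral cohomology. That integer coefficients can see more than any
field was observed in related settings by Albers--Kang \cite{AK} and
Kawamoto--Shelukhin \cite{KS}.

The converse is proved in Section \ref{flexible}. As in \cite{EKP} and
\cite{HS}, we make Hamiltonians small by conjugating them. A commuting
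partition of unity, in the manner of Entov--Polterovich \cite{EnP},
reduces the problem to a single toric fiber, which we push to infinity
along a probe in the sense of McDuff \cite{Mc}. The probes we need
usually leave the moment cone, and we bend them back into $Y$ along
other probes. This is related to the deflected probes of
Abreu--Borman--McDuff \cite{ABM}.

\section{Toric contact manifolds as quotients}\label{quotient}

In this section we fix notation and present the symplectization $SY$ as
a symplectic quotient. By Boyer--Galicki \cite{BG} and Lerman
\cite{Le03}, $Y$ is determined by $C$, which contains no line and is
{\em good}: the normals of the facets through any non-zero point of $C$
are part of a basis of $\ft_\Z$. Let $\sigma\subset\ft$ be the cone
spanned by the $v_i$. For $x\in\inte(C)$ let $S(x)\subset\{1,\dots,d\}$
be the set of indices for which $l_i(x)$ is smallest. Each such $x$ has
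a positive multiple on the boundary of $P$. So $P$ is Delzant iff the
$v_i$, $i\in S(x)$, are part of a basis for every $x\in\inte(C)$.

Choose further lattice vectors $v_{d+1},\dots,v_N\in\inte(\sigma)$ such
that $v_1,\dots,v_N$ generate $\ft_\Z$ and $l_j:=\lan\cdot,v_j\ran>1$ on
$P$ for $j>d$. For example, take a large lattice vector
$v\in\inte(\sigma)$ together with its sums with the elements of a basis.
The $v_i$ define a surjection $(S^1)^N\to T$ whose kernel $G$ is a
connected torus. Its Lie algebra is
$\fg=\{\lambda\in\R^N\mid\sum\lambda_iv_i=0\}$.

Scale the symplectic form on $\C^N$ so that $|z_i|^2$ generates the
rotation $e^{2\pi it}z_i$. The Hamiltonian vector field of $H$ is then
$\pi i\nabla H$. Let $\Phi(z)$ be the orthogonal projection of
$(|z_i|^2)_i$ to $\fg$. Then $\Phi(z)=0$ iff there is an $x\in C$ with
$|z_i|^2=l_i(x)$ for all $i$. Since $C$ is good, $G$ acts freely on
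$\Phi^{-1}(0)-\{0\}$, and by the classification just quoted
$$ SY=(\Phi^{-1}(0)-\{0\})/G. $$
We regard contact Hamiltonians as functions on $SY$ that are homogeneous
of degree one. They are the restrictions to $\Phi^{-1}(0)$ of
$G$-invariant functions on $\C^N$ that are homogeneous of degree two and
smooth away from $0$. The flow of any such extension induces the given
contact isotopy.

\section{Critical points of the Hori--Vafa potential}\label{critical}

Here we show that the potential has a critical point, in a suitable
sense, as soon as $P$ is not Delzant.

\begin{definition}
A point $x\in\inte(C)$ is {\em critical} if there are a field $\K$ of
characteristic zero, a valuation $\nu:\K^*\to\R$, and
$u_1,\dots,u_N\in\K^*$ such that
\begin{equation}\label{crit}
\sum_{i=1}^N u_iv_i=0,\qquad \nu(u_i)=l_i(x),\quad i=1,\dots,N.
\end{equation}
\end{definition}

\noindent The first equation says that $\sum u_ie^{\lan\beta,v_i\ran}$
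is stationary at $\beta=0$. For the Novikov field over $\C$ this is the
critical point condition for the bulk-deformed potential of
\cite[Section 7]{Wo}.

\begin{example}\label{twothree}
For $S^2\times S^2$ with areas $(2,3)$ we have $3(v_1+v_2)=2(v_3+v_4)$
and may take $N=4$. The solutions of the first equation are the
multiples of $(3,3,-2,-2)$. The second forces $\nu(2)>\nu(3)$, so there
is no solution over the Novikov field. For the $2$-adic valuation,
$u=(12,12,-8,-8)$ is a solution with $l(x)=(2,2,3,3)$.
\end{example}

\begin{proposition}\label{exists}
If $P$ is not Delzant then $\inte(C)$ contains a critical point.
\end{proposition}

The argument compares a degenerate choice of coefficients with a generic
one, in the spirit of Kouchnirenko \cite{Ko}. We use two facts about the
integral closure $\overline I$ of an ideal $I$ in a local domain $R$
that is a localization of a finitely generated ring. First,
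$g\in\overline I$ iff $g\in IV$ for every discrete valuation ring $V$
between $R$ and its fraction field \cite[Section 6.8]{HuS}. Second, if
$I$ has height $n$ and is generated by $n$ elements, then $\overline I$
has no embedded primes. This is Ratliff's theorem
\cite[Section 5.4]{HuS}.

\begin{proof}
Choose $x_0\in\inte(C)$ such that the $v_i$, $i\in S:=S(x_0)$, are not
part of a basis, with $S$ minimal. We may take $x_0$ integral. We first
find a relation
\begin{equation}\label{rel}
\sum_{i\in S}\bar c_iv_i=0,\qquad \bar c_i\in k^*,
\end{equation}
over some field $k$. If each $v_j$, $j\in S$, occurs in some rational
relation among these vectors, a generic rational relation will do.
Suppose that some $v_j$ occurs in none. Then $S(x)=S-\{j\}$ for a
suitable $x$ near $x_0$, so by minimality the other vectors are part of
a basis. Hence there is no rational relation at all, and the same
argument applies to every $j\in S$. The vectors are dependent modulo
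some prime while every proper subset is part of a basis, and this gives
\eqref{rel}.

Let $A=\Z[c_1^{\pm1},\dots,c_N^{\pm1}][\sigma\cap\ft_\Z]$ be the
semigroup ring, with monomials $y^v$. The $y^v$ with $v\ne0$ generate a
prime $\fm$ of height $n$. Let $I\subset\fm$ be generated by the $n$
components of
$$ f=\sum_{i=1}^N c_iy^{v_i}v_i\in A\otimes\ft_\Z. $$
Put $\bar c_i=1$ for $i\notin S$, and define $A\to k[t]$ by
$c_i\mapsto\bar c_i$ and $y^v\mapsto t^{\lan x_0,v\ran}$. Let
$\fn\supset\fm$ be the preimage of $(t)$. By \eqref{rel}, the image of
$I$ vanishes to higher order than that of $y^{v_i}$ for $i\in S$. Hence
\begin{equation}\label{notin}
y^{v_i}\notin\overline{IA_\fn},\qquad i\in S.
\end{equation}

We claim that $\fn$ contains a minimal prime of $I$ other than $\fm$.
Otherwise $\overline{IA_\fn}$ is $\fm$-primary by Ratliff's theorem, and
to contradict \eqref{notin} it suffices to show that every $y^{v_i}$
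lies in $\overline{IA_\fm}$. Let $V\supset A_\fm$ be a discrete
valuation ring in the fraction field, with valuation $\nu$, uniformizer
$\varpi$, and residue field $\kappa\supset\Q(c_1,\dots,c_N)$. If $\nu$
is not positive on $\fm$ then $IV=V$. If it is, then
$\nu(y^v)=\lan x,v\ran$ for some $x\in\inte(C)$. Let
$\bar y(v)\in\kappa^*$ be the residue of $y^v\varpi^{-\lan x,v\ran}$,
and put $w_i=c_i\bar y(v_i)$. If some $y^{v_j}$ were not in $IV$, the
leading term of $f$ would vanish:
$$ \sum_{i\in S(x)}w_iv_i=0. $$
Pairing with $x$ gives $\sum w_i=0$. Differentiating this in
$\Omega_{\kappa/\Q}$ gives
$$ 0=\sum_{i\in S(x)}w_i\frac{dc_i}{c_i}+
     \sum_{i\in S(x)}w_i\frac{d\bar y(v_i)}{\bar y(v_i)}. $$
The second sum vanishes because $v\mapsto d\bar y(v)/\bar y(v)$ is
additive. The $dc_i$ are linearly independent and the $w_i$ are
non-zero, a contradiction. This proves the claim.

Let $\fq\subset\fn$ be such a minimal prime. The $v$ with
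$y^v\notin\fq$ are the lattice points of a non-zero face of $\sigma$.
This face cannot be proper, since the $v_i$ in a proper face are part of
a basis and $f\equiv0$ modulo $\fq$. So no $y^v$ lies in $\fq$. After
the $y^v$ are inverted, the substitution $u_i=c_iy^{v_i}$ identifies
$A/I$ with a localization of a polynomial ring over $\Z$, because the
$v_i$ generate $\ft_\Z$. Hence the fraction field $\K$ of $A/\fq$ has
characteristic zero. Choose a discrete valuation $\nu$ of $\K$ that
dominates $(A/\fq)_\fn$. Then $\nu(c_i)=0$, and
$\nu(y^v)=\lan x,v\ran$ for some $x\in\inte(C)$. The elements $u_i$
satisfy \eqref{crit}.
\end{proof}

\section{Orderability via quasimaps}\label{rigid}

Together with Proposition \ref{exists}, the following gives the ``if''
part of Theorem \ref{main}.

\begin{theorem}\label{rigidthm}
If $\inte(C)$ contains a critical point then $Y$ is orderable.
\end{theorem}

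Fix a solution of \eqref{crit}, and rescale $\nu$ and $x$ so that the
numbers $a_i=\nu(u_i)>0$ sum to one. Since $a_i=l_i(x)$, the vector
$a=(a_i)$ is orthogonal to $\fg$.

\subsection{Spaces of quasimaps}

For $E>0$ let $Z_E$ be the space of polynomial maps
$z=(z_1,\dots,z_N):\C\to\C^N$ with
$$ \|z_i\|^2=a_i,\quad i=1,\dots,N,\qquad
   \sum_i a_i\deg(z_i)\le E, $$
where $\|z_i\|^2$ is the mean of $|z_i|^2$ over the unit circle. The
constant maps in $Z_E$ form the lift to $\C^N$ of the toric fiber over
$x$. The torus $(S^1)^N$ acts freely on $Z_E$, and the quotient is a
finite subcomplex of $(\C\PP^\infty)^N$. Its cohomology is
$\Z[\eta_1,\dots,\eta_N]/I_E$, where $\eta_i$ is the Chern class of the
$i$-th standard character and $I_E$ is spanned by the monomials $\eta^m$
with $\lan m,a\ran>E$.

\begin{lemma}\label{euler}
There is a constant $c_0\ge0$, independent of $E$, such that $\eta^m$
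has non-zero pull-back to $H^*(Z_E/G;\Z)$ whenever
$\lan m,a\ran\le E-c_0$.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence $(\mathcal E_r,d_r)$ of the
principal $T$-bundle $Z_E/G\to Z_E/(S^1)^N$. The image of $d_2$ in the
bottom row is the ideal $J$ generated by the forms
$\sum_i\lan w,v_i\ran\eta_i$, $w\in\ft_\Z^\vee$. The base has only even
cohomology, so the other differentials into the bottom row are among
$$ d_{2s}:\mathcal E_{2s}^{2j-2s,\,2s-1}\to\mathcal E_{2s}^{2j,0},
   \qquad 2\le s\le n. $$

Choose an integer $b\ge2$ with $\nu(b)=0$. Raising each coefficient of
$z$ to the $b$-th power and rescaling each $z_i$ defines a map
$\psi:Z_E\to Z_E$ with $\psi(gz)=g^b\psi(z)$. It multiplies each
$\eta_i$ by $b$ and is the $b$-th power map on the fibers, so it acts on
$\mathcal E_r^{2j,q}$ by $b^{j+q}$. Therefore the image of $d_{2s}$
above is annihilated by $b^j(b^{s-1}-1)$.

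If $\eta^m$ pulls back to zero, it follows that
$\kappa\eta^m\in I_E+J$, where $\kappa$ is a power of $b$ times
$\prod_{s=2}^n(b^{s-1}-1)$. Substitute $\eta_i=u_i$. By \eqref{crit}
this annihilates $J$ and sends $I_E$ to elements of valuation greater
than $E$. So $\nu(\kappa)+\lan m,a\ran>E$, and we may take
$c_0=\sum_{s=2}^n\nu(b^{s-1}-1)$.
\end{proof}

\subsection{The action functional upstairs}

Suppose that $Y$ has a positive contractible loop. Let $h^s_t$,
$s\in[0,1]$, generate a smooth family of loops based at the identity,
with $h^0=0$ and $h^1>0$. Extend these functions to $G$-invariant
functions $H^s_t$ on $\C^N$, homogeneous of degree two, with $H^0=0$ and
$H^1>0$ away from the origin. To do so, take a $G$-equivariant tubular
retraction $\mathrm{pr}$ onto $\Phi^{-1}(0)$ in the unit sphere and an
invariant cutoff function $\chi$, and set
$H^s=\chi\cdot(h^s\circ\mathrm{pr})+s(1-\chi)$ on the sphere. After
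replacing the loops by a high iterate we may assume that
\begin{equation}\label{big}
H^1_t(z)\ge c|z|^2,\qquad c:=c_0+1.
\end{equation}

Scalar multiplication on $\C^N$ induces a Reeb flow on $Y$. Fix
$\eps\in(0,1)$ so small that $e^{2\pi i\eps}$ has no fixed point on $Y$,
and put
$$ K^s_t(z)=\eps|z|^2+H^s_t(e^{-2\pi i\eps t}z),\qquad t\in[0,1]. $$
For every $s$ the time-one map of $K^s$ induces $e^{2\pi i\eps}$ on $Y$.
For a loop $z_j(t)=\sum_kz_{jk}e^{2\pi ikt}$ in $\C^N$ of class
$W^{1,2}$ and for $\lambda\in\fg$, define
$$ \cA^s(z,\lambda)=\sum_{j,k}(k-\lambda_j)|z_{jk}|^2
   -\int_0^1K^s_t(z(t))\,dt. $$
This function is $G$-invariant. Its $L^2$-gradient is
\begin{equation}\label{grad}
\Big(\frac{1}{\pi i}\dot z-2\lambda z-\nabla K^s_t(z),\
     -\int_0^1\Phi(z(t))\,dt\Big),
\end{equation}
where $\lambda$ acts diagonally. By homogeneity $\nabla K^s_t$ is
Lipschitz, uniformly in $s$ and $t$. Let $V=V_{M,M'}$ be the space of
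loops with $z_{jk}=0$ unless $-M\le k\le M'$, and let $\mathbb S$ be its
unit sphere for the $L^2$ norm.

\begin{lemma}\label{gradient}
There is a $\delta>0$ with the following property. For every $R$, if $M$
and $M'$ are large enough, the gradient of $\cA^s|_{V\times\fg}$ has
norm at least $\delta$ for all $s$, all $z\in\mathbb S$, and all
$|\lambda|\le R$.
\end{lemma}

\begin{proof}
We first show that \eqref{grad} has norm at least some $2\delta>0$ for
all $s$, all $\lambda$, and all loops of norm one. For
$\ell\in\fg\cap\Z^N$ the map
$(z,\lambda)\mapsto(e^{2\pi i\ell t}z,\lambda+\ell)$ is an isometry
preserving $\cA^s$, so we may assume that $\lambda$ lies in a compact
set. A sequence along which \eqref{grad} tends to zero is bounded in
$W^{1,2}$. So a subsequence converges uniformly to a zero $(z,\lambda)$
of \eqref{grad} with $z\ne0$. Then $z$ is a closed trajectory of
$K^s+\lan\lambda,\Phi\ran$. The function $\Phi$ is conserved along it
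and has mean zero, so it vanishes. Thus $z(0)$ projects to a fixed point
of $e^{2\pi i\eps}$ on $Y$, which is impossible.

Now suppose that the lemma fails for some $R$, along a sequence with
$M,M'\to\infty$. The gradient of the restriction is obtained from
\eqref{grad} by projecting the term $\nabla K^s_t(z)$ to $V$. So the
loops are again bounded in $W^{1,2}$, and along a subsequence
$\nabla K^s_t(z)$ converges in $L^2$. Its component orthogonal to $V$
therefore tends to zero. Hence \eqref{grad} eventually has norm less
than $2\delta$, a contradiction.
\end{proof}

\subsection{Vanishing of an Euler class}

\begin{proof}[Proof of Theorem \ref{rigidthm}]
Assume that there is a positive contractible loop, and keep the notation
above. Choose $b>0$ with $|\partial_sK^s_t(z)|\le b|z|^2$, and put
$R_0=2b/\delta$. Let $D\subset\fg$ be the ball of radius $R_0+1$. Fix
$M$ large enough for Lemma \ref{gradient} with $R=2R_0+1$, and put
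$E=M+c$. Identify $z\in Z_E$ with the loop
$e^{-2\pi iMt}z(e^{2\pi it})$. Take $M'$ so large that the lemma applies
and $Z_E\subset\mathbb S$.

For $z\in Z_E$ we have $\sum_{j,k}k|z_{jk}|^2\le E-M=c$ and
$\sum_{j,k}\lambda_j|z_{jk}|^2=\lan\lambda,a\ran=0$. So by \eqref{big},
$$ \cA^1\le-\eps<0\quad\text{on } Z_E\times D. $$

Let $\nabla\cA^s$ now denote the gradient on $\mathbb S\times\fg$. At
points where $\cA^s=0$ it agrees with the gradient on $V\times\fg$, by
homogeneity in $z$. As $\tau$ runs from $0$ to $1$, flow $Z_E\times D$
along the $G$-equivariant, locally Lipschitz vector field
$$ -R_0\,\frac{\nabla\cA^{1-\tau}}
   {\max(\delta,\|\nabla\cA^{1-\tau}\|)}. $$
The speed is at most $R_0$, so $|\lambda|\le R$ throughout. If
$\cA^{1-\tau}$ reached zero along a trajectory, its $\tau$-derivative at
that moment would be at most $b-R_0\delta<0$. Hence it stays negative.
At $\tau=1$ we obtain a $G$-equivariant map
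$(z',\lambda'):Z_E\times D\to\mathbb S\times\fg$ with
$$ \cA^0(z',\lambda')<0,\qquad |\lambda'-\lambda|\le R_0. $$

Let $\pi_-$ be the projection onto the space $V_-$ of loops with modes
$-M\le k\le0$. Since $\cA^0(z,0)=\sum(k-\eps)|z_{jk}|^2$, the map
$(\lambda',\pi_-z')$ to $\fg\oplus V_-$ vanishes nowhere. On
$Z_E\times\partial D$ the linear homotopy from this map to $(\lambda,0)$
also vanishes nowhere. Consider the vector bundle with fiber
$\fg\oplus V_-$ over $(Z_E/G)\times D$. We have shown that its Euler
class relative to the boundary section $(\lambda,0)$ is zero. This class
is the product of the generator of $H^{\dim\fg}(D,\partial D)$ with the
Euler class of $V_-$. Therefore
$$ (\eta_1\cdots\eta_N)^{M+1}=0\in H^*(Z_E/G;\Z). $$
But $\sum_i(M+1)a_i=M+1=E-c_0$, which contradicts Lemma \ref{euler}.
\end{proof}

\section{Non-orderability via bent probes}\label{flexible}

In this section we assume that $P$ is Delzant and show that $Y$ is not
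orderable. We use the assumption in two ways: each set $S(x)$ indexes
part of a basis, and the vertices of $P$ are lattice points.

\subsection{Negligible sets}

Fix a lattice vector $v\in\inte(\sigma)$. The corresponding Hamiltonian
$F>0$ generates a loop, whose class $\Delta$ in the universal cover is
central. For an autonomous Hamiltonian $h\ge0$ with time-one class
$\phi_h$, define the relative growth (compare \cite{EP})
$$ \gamma(h)=\inf\{\,q/p \mid p,q\in\Z_{>0},\
   \phi_h^p\preceq\Delta^q\,\}. $$
If $h\le h'$ then $\phi_h\preceq\phi_{h'}$. So $\gamma$ is monotone and
$\gamma(h)\le\max(h/F)$. Since $\Delta$ is central, $\gamma$ is
invariant under contactomorphisms isotopic to the identity. If $h$ and
$h'$ Poisson commute then $\phi_{h+h'}^p=\phi_h^p\phi_{h'}^p$, and so
$\gamma(h+h')\le\gamma(h)+\gamma(h')$.

\begin{definition}
A compact subset of $Y$ is {\em negligible} if some $h\ge0$ with
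$\gamma(h)=0$ is positive on it.
\end{definition}

\begin{lemma}\label{neg}
Negligibility is preserved by contact isotopies. A compact set that is
covered by negligible $T$-orbits is negligible. If every $T$-orbit is
negligible then $Y$ is not orderable.
\end{lemma}

\begin{proof}
The first claim is the invariance of $\gamma$. If $h$ is positive on an
orbit, there is a $T$-invariant $h'$ with $0\le h'\le h$ that is
positive on the same orbit. Invariant Hamiltonians commute, so a finite
sum of such functions proves the second claim. If $Y$ itself is
negligible then $F\le kh$ for some integer $k$ and some $h$ with
$\gamma(h)=0$, so $\gamma(F)=0$. Thus $\Delta^p\preceq\Delta^q$ for some
$q<p$. Also $\Delta^q\preceq\Delta^p$. If $Y$ were orderable, the
positive loop $\Delta^{p-q}$ would be contractible, which is impossible.
\end{proof}

\subsection{Probes and their realizations}

Suppose that the $v_k$, $k\in S$, are part of a basis, and let
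$C_S=\{l_k\ge0,\ k\in S\}$. Starting from $T\times C_S$, collapse the
circle generated by $v_k$ over each facet $l_k=0$. The result is a toric
manifold $X_S\cong\C^S\times T^*(S^1)^{n-|S|}$. Removing the fiber over
$0$ and dividing by scaling gives a contact manifold $Y_S$. The same
recipe applied to $C$ gives $Y$. So $Y$ and the various $Y_S$ are
identified over any open cone in which they have the same facets. We
call these identifications the {\em identity}.

From now on, subsets of $\ft^\vee-\{0\}$ are taken up to positive
scaling. The {\em segment} $[a,b]$ is the set of rays in the cone
spanned by independent vectors $a,b$. We write $Y(J)$ for the part of
$Y$ or $Y_S$ lying over $J$, and $L_x$ for the orbit over $x$.

\begin{definition}
A {\em realization} of a segment $J\subset C_S$ is a
coorientation-preserving contact embedding into $Y$ of a neighborhood of
$Y(J)\subset Y_S$. A {\em probe} in $C_S$ is a segment $[a,w]$ such that
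$w\in\ft_\Z^\vee$ and, for some $k\in S$,
$$ l_k(a)=0,\quad l_k(w)=1,\qquad
   l_j(a)>0,\quad l_j(w)=0\quad (j\in S-\{k\}). $$
\end{definition}

\noindent Neither $J$ nor the probe has to lie in $C$. Suppose that
realizations of two adjacent pieces of a segment are both the identity
near the common orbit, and that the images of the two pieces meet only
in that orbit. Then they glue to a realization of the union, because a
local diffeomorphism that is injective on a compact set is injective
near it.

A probe $I=[a,w]$ gives a splitting $X_S=\C\times X'$ in which the
moment map is $x=x'+|z|^2w$, with $l_k(x')=0$. The argument of $z$ is
the angle coordinate $\theta_w$ defined by the character $w$ of $T$. Fix
a Euclidean norm on $\ft^\vee$, and put $\rho=|x'|$ and
$\zeta=z/\sqrt\rho$. Then $Y(I)$ is the union of the set
$\{x'\in\R_{>0}a\}$ and the orbit $L_w$, which is approached as
$\zeta\to\infty$. For a function $f$ on $\C$ and a scale-invariant
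function $\chi(x')$, the contact Hamiltonian
\begin{equation}\label{move}
\rho\,\chi(x')\,f(\zeta)
\end{equation}
is defined where $x'\ne0$. Its flow preserves $x'$ and moves $\zeta$ by
the Hamiltonian flow of $\chi(x')f$.

\begin{lemma}\label{infinite}
Let $x\in\inte(C)$ be an inner point of a probe $I$. If $I$ has a
realization $\iota$ that is the identity near $L_x$, then $L_x$ is
negligible.
\end{lemma}

\begin{proof}
Let $Q$ be a compact neighborhood of $Y(I)$ in the domain of $\iota$.
Over $Q$ we have $F\circ\iota\ge c(\rho+|z|^2)$ for some $c>0$. Choose
$\chi$ equal to one near $a$, with support so close to $a$ that
$\{x'\in\operatorname{supp}\chi\}\subset Q$. Choose $h$ with
$0\le h\le\rho$, positive on $L_x$, and supported in a neighborhood of
$L_x$ on which $\iota$ is the identity, $\chi=1$, and $|\zeta|\le R$.

For $\tau>R$ let $f$ be a compactly supported function whose flow
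translates the disk $|\zeta|\le R$ by $\tau$. By means of $\iota$, the
flow of \eqref{move} extends to a contact isotopy of $Y$. It carries $h$
to a function that is at most $\rho$ and is supported where
$|\zeta|\ge\tau-R$. Hence $\gamma(h)\le1/(c(\tau-R)^2)$. Now let
$\tau\to\infty$.
\end{proof}

The next lemma bends an arbitrary segment into a thin neighborhood of a
realized probe.

\begin{lemma}\label{bend}
Let $I=[a,w]$ be a probe in $C_S$ with an inner point $y\in\inte(C)$,
and let $\iota$ be a realization of $I$ that is the identity near $L_y$.
Let $J^+\cup J^-\subset C_S$ be a segment, divided in two at $y$, that
does not lie in the plane spanned by $I$. Let $O\subset Y$ be a compact
set that agrees with $Y(J^+)$ near $L_y$ and meets $\iota(Y(I))$ only in
$L_y$.
\begin{enumerate}
\item $J^-$ has a realization that is the identity near $L_y$ and under
which the image of $Y(J^-)$ meets $O$ only in $L_y$.
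\item Let $A\subset S^1$ be a closed arc. There is an $R'$, depending
only on $I$, $J^-$ and $A$, such that this image may be taken to lie in
any given neighborhood of $\iota(Y(I)^A)$, where
$$ Y(I)^A=Y(I)\cap\big(\{|\zeta|\le R'\}\cup\{\theta_w\in A\}\big). $$
\end{enumerate}
\end{lemma}

\begin{proof}
The plane of $J^\pm$ does not contain $w$, so $x\mapsto x'$ is injective
on it. In particular $x'\ne0$ on $Y(J^-)$, and $|\zeta|\le R$ there for
some $R$. Fix a direction $\vartheta$ in the interior of $A$. Choose
$R'$ so that all translates of the disk $|\zeta|\le R$ in the direction
$\vartheta$ lie in $\{|\zeta|\le R'\}\cup\{\arg\zeta\in A\}$.

Let $\cN$ be a neighborhood of the compact set $Y(I)^A$ in the domain of
$\iota$. By the assumption on $O$, we may shrink $\cN$ so that
$\cN\cap\iota^{-1}(O)\subset Y(J^+)$. Let $\chi$ take values in $[0,1]$,
vanish near $a$, and equal one outside a slightly larger neighborhood of
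$a$. Let $f$ be the linear function whose flow translates by $\tau$ in
the direction $\vartheta$, and let $\beta$ be the time-one map of
\eqref{move}. It is the identity near $L_y$.

If the support of $1-\chi$ is small enough, then $\beta$ sends the
points of $Y(J^-)$ with $\chi<1$ into $\cN$, for every $\tau$. The
images of the other points approach $L_w\cap\{\theta_w\in A\}$ uniformly
as $\tau\to\infty$. So $\beta(Y(J^-))\subset\cN$ for large $\tau$. Since
$\beta$ preserves $x'$, this set meets $Y(J^+)$ only in $L_y$. The
required realization is $\iota\circ\beta$.
\end{proof}

\subsection{Realizations within a chamber}

For $k\le d$ define the {\em chamber}
$$ U_k=\{x\in C\mid l_k(x)<l_j(x)\text{ for all }j\le d,\ j\ne k\}. $$
The chambers are disjoint, and they contain no vertex of $P$. The
closure of $U_k$ is a polyhedral cone. Its extreme rays are the edges of
the $k$-th facet of $C$ and the vertices $w$ of $P$ with $l_k(w)=1$.

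\begin{proposition}\label{chamber}
\begin{enumerate}
\item Every $y\in U_k\cap\inte(C)$ is an inner point of a probe in
$C_{\{k\}}$ with a realization that is the identity near $L_y$.
\item Let $B=[x,b]\subset C_{\{k\}}$ be a segment that starts at a point
$x\in\inte(C)-U_k$ and immediately enters $U_k$. If $x$ is a vertex of
$P$, assume that $l_k(b)=0$. Let $A\subset S^1$ be a closed arc. Then
there are an initial piece $B^+\subset U_k\cup\{x\}$ of $B$ and a
compact set
$$ K\subset Y(U_k)\cup\bigcup_w\big(L_w\cap\{\theta_w\in A\}\big),
   \qquad K\cap L_x=\emptyset, $$
where $w$ runs over the vertices of $P$ with $l_k(w)=1$, with the
following property. For every neighborhood $\cN$ of $K$, there is a
realization of $B$ that is the identity near $Y(B^+)$ and maps
$Y(B-B^+)$ into $\cN$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a point $a_0$ in the relative interior of the $k$-th facet of $C$.
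Triangulate the other facets of $\overline{U_k}$ using extreme rays
only, and join with $a_0$. This triangulates $\overline{U_k}$. A point
$y\in U_k\cap\inte(C)$ lies in the relative interior of a simplicial
cone $\Sigma$ that has $a_0$ among its generators. Collecting the
generators on which $l_k$ vanishes, we may write
$$ y=a+t_1w_1+\dots+t_qw_q,\qquad t_j>0,\quad q\ge1. $$
Here $a$ lies in the relative interior of the $k$-th facet, the $w_j$
are vertices of $P$ with $l_k(w_j)=1$, and $a,w_1,\dots,w_q$ are
linearly independent.

Put $y_0=a$ and $y_j=y_{j-1}+t_jw_j$. Since $w_j$ is a lattice point,
$$ I_j=[\,y_{j-1}-l_k(y_{j-1})w_j,\ w_j\,] $$
is a probe in $C_{\{k\}}$, and $y_j$ is an inner point of it. Divide it
at $y_{j-1}$ into $I_j^+=[y_{j-1},w_j]\subset U_k\cup\{w_j\}$ and the
remaining piece $I_j^-$, which may leave $C$. For $j=1$ the remaining
piece is the point $a$. For $j<q$ let $Y(I_j)^A$ be the set given by
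Lemma \ref{bend} for $J^-=I_{j+1}^-$, and put
$$ K_0=L_a,\qquad K_j=K_{j-1}\cup\big(Y(I_j^+)\cap Y(I_j)^A\big). $$
Thus $K_j$ is compact and lies over the cone spanned by
$a,w_1,\dots,w_j$.

We claim that for $j\le q$ and every neighborhood $\cN$ of $K_{j-1}$,
the probe $I_j$ has a realization $\iota_j$ that is the identity near
$Y(I_j^+)$ and maps $Y(I_j^-)$ into $\cN$. For $j=1$ take the identity.
Suppose that the claim holds for $j$, and let $\cN$ be an open
neighborhood of $K_j$. By linear independence $K_{j-1}$ is disjoint from
$O:=Y(I_{j+1}^+)$. So we may choose $\iota_j$ to map $Y(I_j^-)$ into
$\cN-O$. Then $\iota_j(Y(I_j))$ meets $O$ only in $L_{y_j}$, and
$\iota_j(Y(I_j)^A)\subset\cN$. Lemma \ref{bend} gives a realization of
$I_{j+1}^-$ with image in $\cN$, which glues with the identity on
$I_{j+1}^+$. This proves the claim. The case $j=q$ gives (1).

For (2), choose $y\in B$ so close to $x$ that $[x,y]-\{x\}$ lies in
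$U_k$ and in the relative interior of a single cone $\Sigma$, and apply
the construction to $y$. Suppose first that $x$ is a vertex of $P$. Then
it is a generator of $\Sigma$, and we order the $w_j$ so that $x=w_q$.
Now $B=I_q$, and we take $B^+=I_q^+$ and $K=K_{q-1}$.

Suppose that $x$ is not a vertex. The plane of $I_q$ meets $\Sigma$ in
$I_q^+\subset U_k\cup\{w_q\}$, so it does not contain $x$. Put
$B^+=I_{q+1}^+=[x,y]$ and $I_{q+1}^-=[y,b]$, and define $K=K_q$ as
above. The set $K$ is disjoint from $L_x$, since $x$ is neither a vertex
nor a point of $U_k$. The set $K_{q-1}$ lies over a proper face of
$\Sigma$, so it is disjoint from all of $Y(B^+)$. Hence the inductive
step applies once more and gives the required realization of $B$.
\end{proof}

\subsection{Negligibility of the toric fibers}

By Lemma \ref{neg}, the following proposition completes the proof of
Theorem \ref{main}.

\begin{proposition}
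If $P$ is Delzant then $L_x$ is negligible for every non-zero $x\in C$.
\end{proposition}

\begin{proof}
{\em Step 1: Interior points that are not vertices of $P$.} Scale $x$ to
lie on the boundary of $P$, and number the facets so that
$S(x)=\{1,\dots,r\}$. If $r=1$, apply Proposition \ref{chamber}(1) and
Lemma \ref{infinite}. Let $r\ge2$. For $k<r$ choose $e_k\in\ft_\Z^\vee$
with $l_j(e_k)=\delta_{jk}$ for $j\le r$. Put $x_1=x$, and
$$ x_{k+1}=x_k+\eps e_k,\qquad M_k=[x_k,x_{k+1}],\qquad k\le r-2. $$
For small $\eps>0$ we have $S(x_k)=\{k,\dots,r\}$, and the embedded path
$\Gamma=\{x\}\cup\bigcup M_k$ lies in $\inte(C)$ and contains no vertex
of $P$. It meets no chamber, since $l_{r-1}$ and $l_r$ are both minimal
along it. Consider the segments
$$ B_k=[x_k,x_k-e_k]\quad(k<r),\qquad B_r=[x_{r-1},e_{r-1}]. $$
Each $B_k$ starts on $\Gamma$, lies in $C_{\{k\}}$, and immediately
enters $U_k$.

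Apply Proposition \ref{chamber}(2) to the $B_k$, with pairwise disjoint
arcs $A_k$. The resulting compact sets are pairwise disjoint. The $k$-th
one is also disjoint from $Y(\Gamma)$ and from $Y(B_j^+)$ for $j\ne k$.
Choose neighborhoods with the same properties. We obtain realizations
$\iota_k$ of the $B_k$ such that the sets $\iota_k(Y(B_k))$ meet each
other and $Y(\Gamma)$ only in the orbits over their starting points.

For $k<r$ the segment $E_k=[x_k-e_k,e_k]$ is a probe in
$C_{\{k,\dots,r\}}$ with inner point $x_k$. Put
$$ O_k=\bigcup_{j<k}\big(Y(M_j)\cup\iota_j(Y(B_j))\big). $$
We show by descending induction that $E_k$ has a realization that is the
identity near $L_{x_k}$ and under which the image of $Y(E_k)$ meets
$O_k$ at most in $L_{x_k}$. For $k=r-1$ we have $E_k=B_{r-1}\cup B_r$,
and we glue $\iota_{r-1}$ and $\iota_r$. For $k<r-1$ we have
$$ E_k=B_k\cup M_k\cup J^-,\qquad J^-=[x_{k+1},e_k]. $$
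Since $l_k>0$ on $J^-$, we may regard $J^-$ as a segment in
$C_{\{k+1,\dots,r\}}$. The vectors $x_{k+1},e_k,e_{k+1}$ are
independent, as one sees by evaluating $l_k,l_{k+1},l_r$. So Lemma
\ref{bend}(1) applies with $I=E_{k+1}$, $J^+=M_k$, and $O=O_{k+1}$. It
gives a realization of $J^-$ whose image meets $O_{k+1}$ only in
$L_{x_{k+1}}$. Gluing it with the identity on $M_k$ and with $\iota_k$
completes the induction. Lemma \ref{infinite}, applied to $E_1$, shows
that $L_x$ is negligible.

\smallskip
{\em Step 2: Vertices of $P$.} Let $x$ be a vertex. Suppose that some
edge of $P$ at $x$ is unbounded, or ends at a vertex whose orbit is
negligible. Let $e$ be its primitive direction. Then for some
$k\in S(x)$ we have $l_j(e)=\delta_{jk}$ for all $j\in S(x)$. The edge
has lattice length at least one. So by Step 1, for small $\eps>0$ all
the points $x+se$ with $0<s\le1+\eps$ lie in $\inte(C)$ and have
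negligible orbits. None of them lies in $\overline{U_k}$.

Apply Proposition \ref{chamber}(2) to $B=[x,x-e]$. The set $K$ lies over
$\overline{U_k}-\{x\}$, so we may take $\cN$ disjoint from
$Y([x,x+(1+\eps)e])$. Gluing with the identity gives a realization of
the piece $[x-e,\,x+(1+\eps)e]$ of the probe $[x-e,e]$ in $C_{\{k\}}$.
Over $x'=x-e$ this piece corresponds to the disk $|z|^2\le2+\eps$, and
$L_x$ corresponds to the circle $|z|^2=1$.

The annulus $1<|z|^2<2+\eps$ has larger area than the disk bounded by
this circle. So a compactly supported Hamiltonian isotopy of the open
disk moves the circle into the annulus. Use \eqref{move} with the
corresponding time-dependent $f$, and with $\chi$ supported near $x-e$
and equal to one there. We obtain a contact isotopy of $Y$ that moves
$L_x$ into a union of negligible orbits. By Lemma \ref{neg}, $L_x$ is
negligible. Since $P$ has an unbounded edge and any two vertices are
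joined by a path of edges, induction shows that the orbit over every
vertex is negligible.

\smallskip
{\em Step 3: Boundary points.} Let $S$ be the set of facets of $C$ that
contain $x$. Near $L_x$ we have $Y=Y_S$, and $L_x$ lies in $\{z=0\}$,
where $z\in\C^S$. Let $\rho>0$ be the norm of the covector in
$T^*(S^1)^{n-|S|}$. A cutoff of the Hamiltonian
$\sqrt\rho\sum_{k\in S}\operatorname{Im}z_k$ moves $L_x$ in a short time
into the part of $Y$ over $\inte(C)$. By Steps 1 and 2 and Lemma
\ref{neg}, $L_x$ is negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABM} M.~Abreu, M.~S. Borman, and D.~McDuff. Displacing
Lagrangian toric fibers by extended probes. {\em Algebr. Geom. Topol.}
14:687--752, 2014.

\bibitem{AK} P.~Albers and J.~Kang. Rabinowitz Floer homology of
negative line bundles and Floer Gysin sequence. {\em Adv. Math.} 431,
2023.

\bibitem{BKK} J.~Bae, J.~Kang, and S.~Kim. Rabinowitz Floer homology for
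prequantization bundles and Floer Gysin sequence. {\em Math. Ann.}, 2024.

\bibitem{BZ} M.~S. Borman and F.~Zapolsky. Quasimorphisms on
contactomorphism groups and contact rigidity. {\em Geom. Topol.}
19:365--411, 2015.

\bibitem{BG} C.~P. Boyer and K.~Galicki. A note on toric contact
geometry. {\em J. Geom. Phys.} 35:288--298, 2000.

\bibitem{CKZ} D.~Cant, E.~Kilgore, and J.~Zhang. Equivariant Floer
cohomology for contactomorphisms of quotient spaces. arXiv:2602.21152.

\bibitem{CZ} C.~Conley and E.~Zehnder. The Birkhoff--Lewis fixed point
theorem and a conjecture of V.~I. Arnold. {\em Invent. Math.} 73:33--49,
1983.

\bibitem{EKP} Y.~Eliashberg, S.~S. Kim, and L.~Polterovich. Geometry of
contact transformations and domains: orderability versus squeezing.
{\em Geom. Topol.} 10:1635--1747, 2006.

\bibitem{EP} Y.~Eliashberg and L.~Polterovich. Partially ordered groups
and geometry of contact transformations. {\em Geom. Funct. Anal.}
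10:1448--1476, 2000.

\bibitem{EnP} M.~Entov and L.~Polterovich. Quasi-states and symplectic
intersections. {\em Comment. Math. Helv.} 81:75--99, 2006.

\bibitem{Gi90} A.~Givental. Nonlinear generalization of the Maslov
index. In {\em Theory of singularities and its applications}, Adv.
Soviet Math. 1, pages 71--103. Amer. Math. Soc., 1990.

\bibitem{Gi95} A.~Givental. A symplectic fixed point theorem for toric
manifolds. In {\em The Floer memorial volume}, Progr. Math. 133, pages
445--481. Birkh\"auser, 1995.

\bibitem{GKPS} G.~Granja, Y.~Karshon, M.~Pabiniak, and S.~Sandon.
Givental's non-linear Maslov index on lens spaces. {\em Int. Math. Res.
Not.}, 2021.

\bibitem{He} J.~Hedicke. A non-orderable overtwisted contact structure
on the sphere. arXiv:2608.12102.

\bibitem{HS} J.~Hedicke and E.~Shelukhin. Non-orderability and the
contact Hofer norm. Preprint, 2024.

\bibitem{HuS} C.~Huneke and I.~Swanson. {\em Integral closure of ideals,
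rings, and modules}. London Math. Soc. Lecture Note Ser. 336. Cambridge
Univ. Press, 2006.

\bibitem{KS} Y.~Kawamoto and E.~Shelukhin. Spectral invariants over the
integers. arXiv:2310.19033.

\bibitem{Ko} A.~G. Kouchnirenko. Poly\`edres de Newton et nombres de
Milnor. {\em Invent. Math.} 32:1--31, 1976.

\bibitem{Le03} E.~Lerman. Contact toric manifolds. {\em J. Symplectic
Geom.} 1:785--828, 2003.

\bibitem{Le04} E.~Lerman. Homotopy groups of $K$-contact toric
manifolds. {\em Trans. Amer. Math. Soc.} 356:4075--4083, 2004.

\bibitem{MP} A.~Marinkovi\'c and M.~Pabiniak. On displaceability of
pre-Lagrangian fibers in contact toric manifolds. {\em Internat. J.
Math.} 27, 2016.

\bibitem{Mc} D.~McDuff. Displacing Lagrangian toric fibers via probes.
In {\em Low-dimensional and symplectic topology}, Proc. Sympos. Pure
Math. 82, pages 131--160. Amer. Math. Soc., 2011.

\bibitem{Mi} I.~Milin. {\em Orderability of contactomorphism groups of
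lens spaces}. PhD thesis, Stanford University, 2008.

\bibitem{Sa} S.~Sandon. Equivariant homology for generating functions
and orderability of lens spaces. {\em J. Symplectic Geom.} 9:123--146,
2011.

\bibitem{Te} B.~Tervil. Translated points for prequantization spaces
over monotone toric manifolds. {\em J. Symplectic Geom.} 19, 2021.

\bibitem{WW} G.~Wilson and C.~T. Woodward. Quasimap Floer cohomology for
varying symplectic quotients. {\em Canad. J. Math.} 65:467--480, 2013.

\bibitem{Wo} C.~T. Woodward. Gauged Floer theory of toric moment fibers.
{\em Geom. Funct. Anal.} 21:680--749, 2011.

\end{thebibliography}
\end{document}
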